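# RUBIN–STARK ELEMENTS OF FUNCTION FIELDS AS SYMBOLS OF TORSION POINTS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We construct the Rubin–Stark elements of abelian extensions of global function fields, in every rank $r$, from torsion points of $r$-dimensional Anderson modules. A group of units acts on such a module by polynomial automorphisms, and this action attaches to a torsion point a class in Milnor's group $K_r$. We prove that this class is the Rubin–Stark element. For $r=1$ this is a theorem of Hayes.

## 0. Introduction

Stark's conjecture for abelian $L$-functions with a simple zero at $s=0$ predicts a distinguished unit. In the classical cases this unit comes from geometry, as the value of a function at a torsion point. For zeros of order $r$, Rubin [17] predicts a distinguished element $\varepsilon$ in an $r$-th exterior power of the unit group. It is natural to ask for a geometric source of $\varepsilon$ as well.

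Let $k$ be a function field of characteristic $p$. For $r=1$, Deligne proved the conjecture by means of $1$-motives (see [21]), and Hayes [9] constructed the unit from torsion points of Drinfeld modules. Only the first method has been extended to all $r$. Popescu [15] proved Rubin's conjecture away from the order of the Galois group, and Burns [5] proved it in full (see also Tan [20]). These proofs define $\varepsilon$ by the $L$-value and then bound its denominator.

In this paper we extend Hayes' theorem to all $r$. Let $V$ be the set of $r$ split primes, and let $A$ be the ring of functions regular outside $V$. Let $\Omega$ be a separably closed field containing $r$ algebraically independent copies of $k$. A rank one shtuka with $r$ zeros gives an action of $A$ on $\mathbf G_a^r$ over $\Omega$. The units of $A$ have rank $r-1$, which is exactly the rank needed to attach to an invariant $0$-cycle $z$ of degree zero a *linking symbol* $\langle z\rangle\in K_r(\Omega)$. Placing the $i$-th factor of a wedge of units over the $i$-th copy of $k$ also turns $\varepsilon$ into an element of $K_r(\Omega)$, without loss of information. Our main result, Theorem 1.6.1, says that these two elements agree when $z$ is a suitable cycle of torsion points. For $r=2$ it writes $\varepsilon$ as a sum of Steinberg symbols over one period of a continued fraction (Proposition 4.1).

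Nekovář and Scholl [14] proposed that higher rank Stark elements should be specializations of a "plectic" polylogarithm (see also [2]). Our theorem realizes this proposal for function fields, where the plectic Galois action itself was constructed by Li-Huerta [13]. The use of cohomology equivariant for a unit group comes from [4] and [12]. Its version in Milnor $K$-theory comes from Sharifi and Venkatesh [18] (see also [22]). The modules are those of Anderson [1]. The new points are the degeneration formula of §2 and the identification of the symbol with $\varepsilon$.

We prove nothing about number fields. We also obtain no new case of Rubin's conjecture, although its $p$-part follows from our formula without any use of crystalline cohomology.

In §1 we define the objects and state the theorem. In §2 we compute what happens when a zero of the shtuka meets a pole, which lowers $r$ by one. The theorem is proved in §3 and made explicit for $r=2$ in §4. The Appendix determines the symbols on a power of a curve which are eigenvectors of the partial Frobenius maps.

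## 1. The objects involved and the main theorem

### 1.1. GENERAL NOTATION

Let $X$ be the smooth projective curve of $k$, with genus $g$ and field of constants $\mathbf F_q$. Let $\mathbf F$ be an algebraic closure of $\mathbf F_q$. We fix disjoint, finite, nonempty sets of primes $V=\{v_1,\dots,v_r\}$, $S_0$ and $T$, and put $S=V\cup S_0$. We also fix an effective divisor $\mathfrak f$ with support $S_0$, and define:

- $A=H^0(X-V,\mathcal O_X)$.
- $\Gamma=\{\gamma\in A^\times:\gamma\equiv1\bmod\mathfrak f\}$. This is free abelian of rank $r-1$, and we orient it.
- $J$, the Picard scheme of line bundles on $X$ trivialized along $\mathfrak f$. The group $\mathrm{Cl}=J(\mathbf F_q)$ is the ray class group of divisors modulo $\mathfrak f$.
- $K/k$, the class field with group $G=\mathrm{Cl}/\langle V\rangle$, and $Y$, its curve.
- $U$, the group of $S$-units of $K$ congruent to $1$ at the primes above $T$.
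- $U_V$, the group of $V$-units of $K$.

Every finite abelian extension of $k$ which is unramified outside $S$ and split at $V$ lies in such a field $K$. We write $\mathbf QB=\mathbf Q\otimes B$. Exterior powers are taken over $\mathbf Z[G]$, and tensor powers over $\mathbf Z$.

### 1.2. RUBIN'S ELEMENT

For a finite set $\Sigma\supseteq S_0$ disjoint from $T$, let
$$\Theta_{\Sigma,T}(s)=\prod_{v\in T}(1-\sigma_v^{-1}\mathrm Nv^{1-s})\prod_{v\notin\Sigma}(1-\sigma_v^{-1}\mathrm Nv^{-s})^{-1}.$$
For a homomorphism $f:K^\times\to\mathbf Q$, put $\tilde f(u)=\sum_{\sigma\in G}f(\sigma u)\sigma^{-1}$. If $f=\mathrm{ord}_w$, we write $\tilde f=\mathrm{Ord}_w$. Choose primes $w_i\mid v_i$ of $K$, and let $\mathrm{Ord}_W=\mathrm{Ord}_{w_1}\wedge\dots\wedge\mathrm{Ord}_{w_r}$.

Let $e_1\in\mathbf Q[G]$ be the idempotent of the trivial character. Put $\mathcal R=\mathbf Q\wedge^rU_V$ if $|S_0|\ge2$, and $\mathcal R=\mathbf Q\wedge^rU_V\oplus e_1\mathbf Q\wedge^rU$ if $|S_0|=1$. By the unit theorem, $e_1\mathbf Q\wedge^rU_V=0$ and $\mathrm{Ord}_W$ is injective on $\mathcal R$.

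Rubin's regulator is $\prod_i\log\mathrm Nv_i\cdot\mathrm{Ord}_W$. The coefficient of $s^r$ in $\Theta_{S,T}(s)$ is $\prod_i\log\mathrm Nv_i\cdot\Theta_{S_0,T}(0)$. Hence the Rubin–Stark element is the unique $\varepsilon\in\mathcal R$ with
$$\mathrm{Ord}_W(\varepsilon)=\Theta_{S_0,T}(0).\tag{1}$$
Changing the $w_i$ multiplies $\varepsilon$ by an element of $G$.

Let $H$ be the kernel of the product map $G^r\to G$. Define $\mathrm{Alt}:\mathbf Q\wedge^rK^\times\to(\mathbf QK^\times)^{\otimes r}$ by
$$\mathrm{Alt}(u_1\wedge\dots\wedge u_r)=\sum_{\pi\in\mathfrak S_r}\sum_{h\in H}\mathrm{sgn}(\pi)\,h_1u_{\pi(1)}\otimes\dots\otimes h_ru_{\pi(r)}.$$

**Lemma 1.2.1.**

(1) *The map $\mathrm{Alt}$ is an isomorphism onto the space of alternating $H$-invariant tensors.*

(2) *The number $(f_1\otimes\dots\otimes f_r)(\mathrm{Alt}\,\eta)$ is the coefficient of $1$ in $(\tilde f_1\wedge\dots\wedge\tilde f_r)(\eta)$.*

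**Proof.** Over $\mathbf C$, the $H$-invariant tensors form $\bigoplus_\chi(e_\chi\mathbf CK^\times)^{\otimes r}$. On each summand $\mathrm{Alt}$ is $|H|$ times the antisymmetrization map, which gives (1). Expanding the determinant gives (2). $\square$

By (2), Rubin's integrality conditions on $\varepsilon$ say precisely that $\mathrm{Alt}\,\varepsilon\in U^{\otimes r}$.

### 1.3. MILNOR $K$-THEORY

We write $K_n$ for Milnor's groups and $\mathcal K_n$ for the associated Zariski sheaves. Residues are normalized by $\partial\{u_1,\dots,u_{n-1},\pi\}=\{\bar u_1,\dots,\bar u_{n-1}\}$. A "discrete valuation ring" will always be the local ring of a normal $\mathbf F$-variety at a prime divisor. Let $\mathcal W$ be smooth over such a ring $R$, or over a field containing $\mathbf F$. We will use the following facts.

(a) The Gersten complex resolves $\mathcal K_n$ on $\mathcal W$ [11]. So, for $Z$ closed of pure codimension $n$, the group $H^i_Z(\mathcal W,\mathcal K_n)$ is zero for $i\ne n$, and is free on the components of $Z$ for $i=n$. Flat pull-back acts on it as on cycles. If $t_1,\dots,t_n$ are regular parameters at the generic point of a component, the Čech cocycle $\{t_1,\dots,t_n\}$ represents that component there, up to a sign depending only on $n$.

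(b) If $\mathcal W$ is smooth over $R$, with special fibre $\mathcal W_s$, the residue gives isomorphisms $H^i_{\mathcal W_s}(\mathcal W,\mathcal K_n)\simeq H^{i-1}(\mathcal W_s,\mathcal K_{n-1})$. They commute with pull-back by $R$-morphisms. This follows from (a).

(c) $H^i(\mathcal W\times\mathbf A^1,\mathcal K_n)=H^i(\mathcal W,\mathcal K_n)$ [16, Proposition 8.6].

(d) On fields, $\mathbf QK_n$ is injective under algebraic extensions and satisfies Galois descent. On a smooth projective curve, the norms of the residues of a symbol add up to zero (Weil reciprocity). See [8, Chapter 7].

(e) If $\Omega$ is separably closed of characteristic $p$ and $n\ge2$, then $K_n(\Omega)$ is a torsion-free $\mathbf Z_{(p)}$-module [3], [10].

### 1.4. THE LINKING SYMBOL

Let a free abelian group $\Delta$ of finite rank act on $\mathcal W$. Let $P_\bullet$ be the Koszul resolution of $\mathbf Z$ over $\mathbf Z[\Delta]$, and let $I^\bullet$ be the complex of global sections of the Godement resolution of $\mathcal K_n$. The total complex $\mathrm{Hom}_\Delta(P_\bullet,I^\bullet)$ is contravariant for equivariant morphisms. We denote its cohomology by $H^i(\mathcal W,\Delta;\mathcal K_n)$. The isomorphisms in (a)–(c) come from equivariant quasi-isomorphisms, so they apply to these groups.

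Let $R$ be a field or a discrete valuation ring. Suppose that $\Delta$ has rank at most $r-1$ and acts on $E\simeq\mathbf A^r_R$ by $R$-automorphisms fixing the zero section. Then $H^r(\Delta,K_r(R))=0$, so (a) and (c) give an exact sequence
$$0\longrightarrow H^{r-1}(\Delta,K_r(R))\longrightarrow H^{r-1}(E-0,\Delta;\mathcal K_r)\xrightarrow{\ \text{index}\ }\mathbf Z\longrightarrow0.\tag{2}$$

Now take $\Delta=\Gamma$, and choose a class $\theta$ of index $1$. Let $z=\sum_{y\in D}n_y[y]$ be a $\Gamma$-invariant sum of sections of $E-0$, with $\sum n_y=0$. Pull $\theta$ back to $H^{r-1}(\Gamma,\bigoplus_DK_r(R))$ and apply the map $(a_y)\mapsto\sum n_ya_y$.

**Definition 1.4.1.** The resulting element $\langle z\rangle\in H^{r-1}(\Gamma,K_r(R))=K_r(R)$ is the *linking symbol* of $z$.

Since $z$ has degree zero, (2) shows that $\langle z\rangle$ is independent of $\theta$. It commutes with base change. Replacing $\Gamma$ by a subgroup of index $m$ multiplies it by $m$. For $r=1$ it is the product $\prod y^{n_y}$.

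**Lemma 1.4.2.** *Let $f:E\to E_1$ be a $\Gamma$-equivariant isogeny of groups isomorphic to $\mathbf G_a^r$, over an algebraically closed field. Let $d$ be its inseparable degree, and assume that $z$ avoids $\ker f$. Then, in $\mathbf QK_r$,*
$$\langle f_*z\rangle=d\,\Big\langle\sum_{y\in\ker f}(z+y)\Big\rangle,$$
*where $z+y$ is the translate of $z$ by $y$.*

**Proof.** We may shrink $\Gamma$ so that it fixes the points of $\ker f$. Let $\theta_1$ have index $1$ on $E_1$, and let $t_y$ be translation by $y$. The class $f^*\theta_1-d\sum_yt_y^*\theta$ has index zero at each point of $\ker f$. It therefore extends to $E$, so it is constant and vanishes on $z$. $\square$

### 1.5. SHTUKAS AND THEIR MODULES

Fix points $\infty_i\in X(\mathbf F)$ above the $v_i$. Let $R\supseteq\mathbf F$ be a field or a discrete valuation ring, and let $\tau=\mathrm{id}\times\mathrm{Frob}_q$ on $X_R=X\times_{\mathbf F_q}\mathrm{Spec}\,R$. We identify a point $\xi\in X(R)$ with its graph, and write $\xi^{(a)}=(\tau^a)^*\xi$.

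A *shtuka* with zeros $\xi_1,\dots,\xi_r\in X(R)$ is a line bundle $\mathcal N$ on $X_R$ together with an isomorphism
$$\tau^*\mathcal N\simeq\mathcal N\Big(\sum_i\infty_i-\sum_i\xi_i\Big).$$
This gives a $q$-semilinear operator $\tau$ on $M=H^0((X-V)_R,\mathcal N)$, which commutes with $A$. Thus $M$ is a module over the twisted polynomial ring $R\{\tau\}$.

For $a\in\mathbf Z$, define divisors by $D_i(0)=0$ and $D_i(a+1)=D_i(a)+\infty_i^{(a)}$. For $n\in\mathbf Z^r$, put $\mathcal N(n)=\mathcal N(\sum_iD_i(n_i))$. Let $\mathbf e_i$ be the standard basis of $\mathbf Z^r$, and let $\mathbf 1=\sum\mathbf e_i$. Then
$$\tau^*\mathcal N(n)\simeq\mathcal N(n+\mathbf 1)\Big(-\sum_i\xi_i\Big).\tag{3}$$
Let $n^0=(g-1-\deg\mathcal N)\,\mathbf e_1$, so that $\mathcal N(n^0)$ has degree $g-1$.

We call the zeros *admissible* if, at the closed point of $R$, the point $\xi_r$ does not lie above $v_1$, and $\xi_1,\dots,\xi_{r-1}$ are algebraically independent over $\mathbf F(\xi_r)$.

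**Lemma 1.5.1.**

(1) *If the zeros are admissible, then $\mathcal N(n^0)$ has no cohomology.*

(2) *Suppose that $\mathcal N(n^0)$ has no cohomology. Then $H^0(\mathcal N(n^0+\mathbf e_i))$ is free of rank one over $R$; let $m_i$ be a basis. If no zero meets $V$, then $m_1,\dots,m_r$ is an $R\{\tau\}$-basis of $M$.*

**Proof.** (1) We may assume that $R$ is a field. By Lang's theorem, the classes of shtukas of a given degree form a scheme finite over $X^r_{\mathbf F}$. So our shtuka specializes to one with zeros $\infty_2,\dots,\infty_r,\xi_r$. By semicontinuity we are reduced to $r=1$, where the statement is Drinfeld's lemma [6]. We recall the argument.

Let $a$ be minimal such that $\mathcal N(a)$ has a section $m\ne0$. By (3), $\tau^jm$ is a section of $\mathcal N(a+j)$ but not of $\mathcal N(a+j-1)$. Hence $h^0(\mathcal N(a+j))=j+1$ for all $j\ge0$. Riemann–Roch for large $j$ gives $\deg\mathcal N(a)=g$, which proves the claim.

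(2) For $n\ge n^0$ we have $H^1(\mathcal N(n))=0$ and $H^0(\mathcal N(n))=H^0(\mathcal N(n)/\mathcal N(n^0))$. If no zero meets $V$, then (3) shows that $\tau^jm_i$ generates $\mathcal N(n^0+j\mathbf 1+\mathbf e_i)/\mathcal N(n^0+j\mathbf 1)$. Hence the $\tau^jm_i$ form an $R$-basis of $M$. $\square$

In the situation of (2), with no zero meeting $V$, put $E=\mathrm{Spec}\,R[m_1,\dots,m_r]$. Its points are the $R$-linear functionals $y$ on $M$ with $y(\tau m)=y(m)^q$. So $E\simeq\mathbf G_a^r$ carries an action of $A$.

For a nonzero ideal $\mathfrak n$ of $A$, the points of $E[\mathfrak n]$ are the functionals which factor through $M/\mathfrak nM$. This is a free $R$-module of rank $\deg\mathfrak n$, so $E[\mathfrak n]$ is finite and flat of order $\mathrm N\mathfrak n$. If no zero meets $\mathfrak n$, then $E[\mathfrak n]$ is étale, and its geometric fibres are isomorphic to $A/\mathfrak n$.

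### 1.6. THE THEOREM

Let $\Omega$ be a separable closure of $\mathbf F(X^r)$. Let $\xi_i\in X(\Omega)$ be the $i$-th projection, which we also view as an embedding $k\to\Omega$. By Lang's theorem there are shtukas $\mathcal N$ over $\Omega$ with these zeros.

For a generator $x$ of $E[\mathfrak f]$, define
$$z_T(x)=\sum_{T'\subseteq T}\ \prod_{v\in T-T'}(-\mathrm Nv)\sum_{y\in E[T']}[x+y],$$
where $E[T']$ is the kernel of the ideal $\prod_{v\in T'}v$. This cycle is $\Gamma$-invariant, has degree zero, and avoids $0$.

Let $\iota=(\iota_1,\dots,\iota_r)$, where $\iota_i:K\to\Omega$ extends $\xi_i$. We put
$$\{u_1\otimes\dots\otimes u_r\}_\iota=\{\iota_1u_1,\dots,\iota_ru_r\}.$$
By Proposition A.1 this embeds $(\mathbf QK^\times)^{\otimes r}$ in $\mathbf QK_r(\Omega)$.

**Theorem 1.6.1.** *Let $r\ge2$. Then $\mathrm{Alt}\,\varepsilon\in\mathbf Z_{(p)}\otimes U^{\otimes r}$. For every pair $(\mathcal N,x)$ as above there is a choice of $\iota$ such that*
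$$\langle z_T(x)\rangle=\pm\{\mathrm{Alt}\,\varepsilon\}_\iota\qquad\text{in }K_r(\Omega).$$

The sign depends only on the orientation of $\Gamma$. The choice of $\iota$ corresponds to the choice of the primes $w_i$.

**Remark.** Let $\varepsilon_0$ be the Rubin–Stark element of a subextension $K_0/k$, for the same $S$ and $T$ and the primes below the $w_i$. Lemma 1.2.1 and (1) give $\mathrm{Alt}\,\varepsilon_0=\sum_{\sigma\in G(K/K_0)}\mathrm{Alt}(\sigma\varepsilon)$. So the theorem describes all Rubin–Stark elements of $k$ of rank at least $2$.

## 2. Degenerations (changing $V$ and $r$)

In this section $R$ is a discrete valuation ring, with uniformizer $\pi$ and field of fractions $L$. We consider a shtuka $\mathcal N$ over $R$ with admissible zeros. All torsion points that occur are assumed to be rational over $L$.

**Proposition 2.1.** *Assume that no zero meets $V$. Let $z$ be a $\Gamma$-invariant cycle of torsion points, of degree zero. Suppose that the annihilator of each point of $z$ is divisible by a prime which meets no zero. Then $\partial\langle z\rangle=0$.*

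**Proof.** By Lemma 1.5.1, $E$ is an affine space over $R$. Each point $y$ of $z$ extends to a section, because the schemes $E[\mathfrak n]$ are finite. Some multiple $ay$, with $a\in A$, is a nonzero section of an étale group scheme $E[\mathfrak p]$. Hence $y$ does not reduce to $0$. So $\langle z\rangle$ is defined over $R$ and comes from $K_r(R)$. $\square$

Now let $r\ge2$, and suppose that $\xi_r$ reduces to $\infty_r$ transversally. This means that $\xi_r$ pulls a local parameter at $\infty_r$ back to a uniformizer. Let $V'=V-\{v_r\}$, and let $A'$ and $\Gamma'$ be the objects attached to $V'$. Write $\Gamma=\Gamma'\times\gamma^{\mathbf Z}$ with $e=\mathrm{ord}_{v_r}\gamma>0$. Then $e$ is the index of $\langle V'\rangle$ in $\langle V\rangle\subseteq\mathrm{Cl}$.

On the special fibre, the zero $\xi_r$ cancels the pole $\infty_r$. Hence the reduction of $\mathcal N(-jv_r)$ is a shtuka for $V'$, and we let $E'_j\simeq\mathbf G_a^{r-1}$ be its module. Let $E$ be the module of $\mathcal N$ over $L$.

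Put $\mathfrak n=\mathfrak f\prod_{v\in T}v$. The points of $E[\mathfrak n]$ are $R$-valued functionals on $M/\mathfrak nM$. Since no zero meets $\mathfrak n$, reducing them gives isomorphisms $E[\mathfrak n]\simeq E'_j[\mathfrak n]$. For a generator $x$ of $E[\mathfrak f]$, let $x_j\in E'_j$ be its image.

**Proposition 2.2.** *With a sign depending only on $r$ and the orientations,*
$$\partial\langle z_T(x)\rangle=\pm\sum_{j=0}^{e-1}\langle z_T(x_j)\rangle.$$

**Proof. Step 1.** We construct a model $E_0$ of $E$ over $R$.

Put $N(a)=H^0((X-V')_R,\mathcal N(D_r(a)))$ and $d=\deg v_r$. The $R$-module $N(a+1)/N(a)$ is free of rank one. By (3), the image of $R\tau N(a)$ in it is cut out by the divisor $\sum\xi_i$ at the point $\infty_r^{(a)}$. Therefore
$$N(a)+R\tau N(a)=\begin{cases}N(a+1),&d\nmid a,\\ N(a)+\pi N(a+1),&d\mid a.\end{cases}\tag{4}$$

Let $M^0=R\{\tau\}N(1)$, which is stable under $A'$. We claim that $M^0$ is free over $R\{\tau\}$ on $m_1,\dots,m_r$. These elements are independent by Lemma 1.5.1, applied over $L$. To see that they generate, put
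$$B'_j=H^0\big(\mathcal N(n^0+j(\mathbf 1-\mathbf e_r))\big),\qquad B_j=H^0\big(\mathcal N(n^0+j(\mathbf 1-\mathbf e_r)+\mathbf e_r)\big).$$
Then $B_1=\bigoplus Rm_i$ and $\bigcup B_j=N(1)$. No zero meets $V'$, so (3) gives $B_{j+1}=B_j+R\tau B'_j$ for $j\ge1$. Since $B'_j\subseteq B_j$, the claim follows.

Thus $E_0=\mathrm{Spec}\,R[m_1,\dots,m_r]$ is a model of $E$ with an action of $A'$. By (4), the map $N(0)/\pi\to M^0/\pi$ commutes with $\tau$. Its source is the module of the reduced shtuka, which is free on $m_1,\dots,m_{r-1}$. So we obtain an $A'$-equivariant map $p_0:E_{0,s}\to E'_0$, which is the projection to the first $r-1$ coordinates.

**Step 2.** Apply Step 1 to $\mathcal N(-jv_r)$. This gives modules $M^j=R\{\tau\}N(1-jd)$, models $E_j$ of $E$, and projections $p_j:E_{j,s}\to E'_j$. Let $\ell_j$ be the line $p_j^{-1}(0)$.

The inclusions $M^{j+1}\subseteq M^j$ give $\Gamma'$-equivariant maps $\delta_j:E_j\to E_{j+1}$, equal to the identity on $E$. Since $\gamma M^0=M^e$, the action of $\gamma$ on $E$ extends to an isomorphism $E_e\to E_0$.

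By (4), $M^1=R\{\tau\}N(0)$, and this module contains $m_1,\dots,m_{r-1}$ and $\pi m_r$. Conversely, each element of $N(0)$ is an additive polynomial whose reduction modulo $\pi$ does not involve $m_r$. Therefore
$$\delta_0^{-1}(0)\ \text{ is defined by the ideal }\ (m_1,\dots,m_{r-1},\pi m_r).$$
The same holds for every $j$. So $\delta_j^{-1}(0)$ is the reduced union of the zero section and $\ell_j$. By §1.3(a), in cohomology with supports we have
$$\delta_j^*[0]=[0]+[\ell_j].\tag{5}$$

**Step 3.** Write $C^\bullet(\,\cdot\,)$ for the $\Gamma'$-equivariant complex of §1.4, with coefficients in $\mathcal K_r$. For $0\le j<e$, choose a cocycle $\kappa_j\in C^{r-1}(E_j-0)$ of index $1$. Put $\kappa_e=\gamma^*\kappa_0$, a cocycle on $E_e-0$. Let $\mathcal W_j=E_j-(0\cup\ell_j)$, and set
$$b_j=\delta_j^*\kappa_{j+1}-\kappa_j\in C^{r-1}(\mathcal W_j).$$

On the generic fibre $b_j$ has index zero. As $\Gamma'$ has rank $r-2$, sequence (2) shows that $b_j=d\eta_j$ there, for some $\eta_j\in C^{r-2}(E-0)$. Summing over $j$ gives $\gamma^*\kappa_0-\kappa_0=d\sum\eta_j$.

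The $\Gamma$-equivariant complex is the mapping fibre of $\gamma^*-1$ on $C^\bullet(E-0)$. Hence $(\kappa_0,\sum\eta_j)$ represents a class $\theta$ of index $1$. Let $z=z_T(x)$, with support $D$. For a cochain $\eta$ of degree $r-2$, let $\eta(z)\in K_r(L)$ be the weighted sum of its values at the points of $D$. Then
$$\langle z\rangle=\pm\sum_j\eta_j(z).\tag{6}$$

The pair $(b_j,\eta_j)$ is a cocycle on $\mathcal W_j$ with supports in the special fibre. That fibre is $p_j^{-1}(E'_j-0)$, an affine line over $E'_j-0$. By §1.3(b) and (c), the pair defines a class
$$\theta_j\in H^{r-2}(E'_j-0,\Gamma';\mathcal K_{r-1}).$$
By (5), the boundary of $b_j$ on $E_j$ is $[\ell_j]$. So $\theta_j$ has index $\pm1$, with a sign depending only on $r$.

The points of $D$ extend to sections of $\mathcal W_j$, because their images in $E'_j$ are nonzero. Let $D_R$ be the disjoint union of these sections. We have $H^{r-1}(D_R,\Gamma';\mathcal K_r)=0$, so we can write $\kappa_j|_{D_R}=d\beta_j$, and we may take $\beta_e=\gamma^*\beta_0$.

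On $D_R$ the pair $(b_j,\eta_j)$ is cohomologous to $(0,\eta_j-\beta_{j+1}+\beta_j)$. By the functoriality in §1.3(b),
$$\langle z_T(x_j)\rangle=\pm\,\partial\big(\eta_j(z)-\beta_{j+1}(z)+\beta_j(z)\big),$$
with a sign independent of $j$. Since $z$ is $\gamma$-invariant, $\beta_e(z)=\beta_0(z)$. Summing over $j$ and using (6) concludes the proof. $\square$

## 3. Proof of the main theorem

### 3.1. THE $r=1$ CASE

Here $E$ is a rank one Drinfeld $A$-module of generic characteristic. Over an algebraically closed field it is isomorphic to a sign-normalized one. We use the following results of [9].

**Theorem 3.1.1 (Hayes).** *Let $r=1$. Let $\rho$ be a sign-normalized rank one Drinfeld $A$-module, and let $\lambda$ generate $\rho[\mathfrak f]$.*

(1) *The element $\lambda$ lies in an abelian extension of $k$ unramified outside $S$. For every ideal $\mathfrak c$ prime to $\mathfrak f$, one has $\sigma_{\mathfrak c}(\lambda)=\prod_{y\in\rho[\mathfrak c]}(\lambda+y)$.*

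(2) *The power $\lambda^{\mathrm Nv_1-1}$ lies in $K$. For some prime $w\mid v_1$, one has $\mathrm{Ord}_w(\lambda^{\mathrm Nv_1-1})=(\mathrm Nv_1-1)\,\Theta_{S_0,\emptyset}(0)$.*

By (1), $\langle z_T(\lambda)\rangle$ is obtained by applying $\prod_{v\in T}(\sigma_v-\mathrm Nv)$ to $\lambda$. So, for $r=1$, the symbol defines an element of $\mathbf QK^\times$, and for every $w\mid v_1$,
$$\mathrm{Ord}_w\langle z_T(x)\rangle\in G\cdot\Theta_{S_0,T}(0).\tag{7}$$

### 3.2. THE SYMBOL IN A FAMILY

Let $r\ge1$. For a divisor $D$ prime to $\mathfrak f$, we trivialize $\mathcal O(D)$ along $\mathfrak f$ by the section $1$. Let
$$\mathcal C=\{(\xi,\mathcal P)\in(X-S_0)_{\mathbf F}\times J_{\mathbf F}:\ \tau^*\mathcal P\otimes\mathcal P^{-1}=\mathcal O(\infty_1-\xi)\}.$$
By Lang's theorem, $\mathcal C$ is an étale $\mathrm{Cl}$-torsor over $(X-S_0)_{\mathbf F}$.

The map $\varphi(\xi,\mathcal P)=(\xi^{(1)},\mathcal P(-\xi))$ lifts the Frobenius of $X$ and commutes with $\mathrm{Cl}$. Above a prime $v$, the power $\varphi^{\deg v}$ is translation by $-v$. Thus $\varphi$ descends $\mathcal C/\langle V\rangle$ to a connected $G$-cover over $\mathbf F_q$, which has the same split primes as $K$. We may therefore identify $\mathcal C/\langle V\rangle$ with a dense open subset of $Y_{\mathbf F}$, and $\varphi$ with the Frobenius of $Y$.

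Choose $\mathcal P_0\in J(\mathbf F)$ with $\tau^*\mathcal P_0\otimes\mathcal P_0^{-1}=\mathcal O(\sum\infty_i-r\infty_1)$. A point $(\xi_i,\mathcal P_i)_i$ of $\mathcal C^r$ gives a shtuka
$$\mathcal N=\mathcal P_0\otimes\mathcal P_1\otimes\dots\otimes\mathcal P_r\otimes\omega_X(\mathfrak f),$$
where the isomorphism is the one compatible with the trivializations along $\mathfrak f$. The sum of the residues along $\mathfrak f$ is a point $x\in E[\mathfrak f]$. It is a generator, because the residue pairing is perfect.

Every pair $(\mathcal N,x)$ of §1.6 arises from a point of $\mathcal C^r(\Omega)$. Indeed, the $\tau$-invariant trivializations of $\mathcal N\otimes\omega_X(\mathfrak f)^{-1}$ along $\mathfrak f$ and the generators of $E[\mathfrak f]$ are both torsors under $(A/\mathfrak f)^\times$. So $x$ comes from such a trivialization. The resulting point of $J(\Omega)$ differs from $\mathcal P_0\otimes\dots\otimes\mathcal P_r$ by an element of $\mathrm{Cl}$, which can be absorbed into $\mathcal P_1$.

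For a reduced scheme $Z$, let $\mathbf QK_r(Z)$ denote the product of the groups $\mathbf QK_r$ of the function fields of its components. By Galois descent, the symbols $\langle z_T(x)\rangle$ at the generic points of $\mathcal C^r$ define an element $c_V\in\mathbf QK_r(\mathcal C^r)$.

**Proposition 3.2.1.** *There is a unique $\eta\in\mathbf Q\wedge^rK^\times$ with $c_V=\{\mathrm{Alt}\,\eta\}$.*

**Proof.** Twisting $\mathcal N$ by an $\mathbf F_q$-rational divisor supported on $V$ does not change $(E,x)$. So $c_V$ is invariant under all $(a_i)\in\mathrm{Cl}^r$ with $\sum a_i\in\langle V\rangle$. It therefore descends to an $H$-invariant element of $\mathbf QK_r(Y^r_{\mathbf F})$. It is also invariant under permutations of the factors.

Applying $\varphi$ to the $i$-th factor replaces $\mathcal N$ by $\mathcal N(-\xi_i)$. The module of $\mathcal N(-\xi_i)$ has codimension one in $M$ and contains $\tau M$. Its inclusion in $M$ gives an $A$-linear, purely inseparable isogeny of degree $q$, which respects $x$. Lemma 1.4.2 gives $\varphi_i^*c_V=qc_V$.

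By Proposition A.1, $c_V=\{t\}$ for a unique tensor $t$. This tensor is $H$-invariant, and it is alternating because symbols are anticommutative. We conclude by Lemma 1.2.1. $\square$

**Proposition 3.2.2.** *The element $\eta$ lies in $\mathcal R$.*

**Proof.** Let $y\in Y(\mathbf F)$ be a point not above $V$, and let $\partial_y$ be the residue along $Y^{r-1}_{\mathbf F}\times\{y\}$. On tensors, $\partial_y$ is the contraction of the last factor with $\mathrm{ord}_y$.

Extend the valuation of a component of this divisor to a finite extension over which the shtuka and the torsion points below are defined. Let $R$ be the valuation ring. The bundle $\mathcal N$ extends to $X_R$, and its structural isomorphism extends up to a power of $\pi$. Replacing $\mathcal N$ by $\pi\mathcal N$ changes the exponent by $q-1$. So, after a further extension, we have a shtuka over $R$. Its zeros are admissible, and they meet only the prime below $y$.

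By Proposition 2.1, $\partial_yc_V=0$ whenever $S_0$ contains a prime not below $y$. Since $\mathrm{Alt}\,\eta$ is alternating, it follows that $\eta\in\mathbf Q\wedge^rU$, and that $\eta\in\mathbf Q\wedge^rU_V$ if $|S_0|\ge2$.

Now let $\mathfrak q\notin S\cup T$ be a prime. Translating $\mathcal P_1$ by $-\mathfrak q$ replaces $E$ by $E/E[\mathfrak q]$. By Lemma 1.4.2, it changes $c_V$ by the symbol of
$$\sum_{0\ne y'\in E[\mathfrak q]}\big(z_T(x)+y'\big).$$
The annihilator of each point of this cycle is divisible by two distinct primes. So Proposition 2.1 applies to it for every $y$ not above $V$. By Chebotarev's theorem, $(\sigma-1)\eta\in\mathbf Q\wedge^rU_V$ for all $\sigma\in G$. Hence $(1-e_1)\eta\in\mathbf Q\wedge^rU_V$, which settles the case $|S_0|=1$. $\square$

### 3.3. ARBITRARY $r$

**Proof of Theorem 1.6.1.** For $i\ge2$, choose $y_i\in\mathcal C(\mathbf F)$ above $\infty_i$. We may assume that $w_i$ is the prime of $K$ below $y_i$.

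Since $\mathcal C$ is étale over $X$, Proposition 2.2 applies along $\mathcal C^{r-1}\times\{y_r\}$, after an unramified extension. The reduced family is the family of §3.2 for $V'$, with $\mathcal P_0$ multiplied by the bundle of $y_r$. If $t_a$ denotes translation of the first factor by $a\in\mathrm{Cl}$, we obtain
$$\partial_{y_r}c_V=\pm\sum_{a\in\langle V\rangle/\langle V'\rangle}t_a^*c_{V'}.$$

Let $K'$ be the class field with group $\mathrm{Cl}/\langle v_1\rangle$. By Proposition 3.2.1, $c_{\{v_1\}}\in\mathbf QK'^\times$. Repeating the last formula gives
$$u:=\partial_{y_2}\cdots\partial_{y_r}c_V=\pm\,\mathrm N_{K'/K}\,c_{\{v_1\}}\qquad\text{in }\mathbf QK^\times.$$
By (7), $\mathrm{Ord}_{w_1}(u)=\pm\sigma\,\Theta_{S_0,T}(0)$ for some $\sigma\in G$.

On the other hand, Lemma 1.2.1(2), applied to the conjugates of $\eta$, gives $\mathrm{Ord}_{w_1}(u)=\mathrm{Ord}_W(\eta)$. By Proposition 3.2.2 and (1), $\eta=\pm\sigma\varepsilon$.

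The point of $\mathcal C^r(\Omega)$ which gives $(\mathcal N,x)$ determines embeddings $\iota_i$. Replacing $\iota_1$ by $\iota_1\sigma$, we obtain the formula of the theorem in $\mathbf QK_r(\Omega)$.

It remains to prove the integrality statement; by §1.3(e) the formula then holds in $K_r(\Omega)$. An element of $U$ which is a $p$-th power in $K$ is a $p$-th power in $U$. So the logarithmic derivatives of a basis of $U$ are independent over $\mathbf F_p$. They are fixed by the Cartier operator, and hence independent over $\mathbf F$. Therefore the map
$$(\mathbf F\otimes U)^{\otimes_{\mathbf F}r}\longrightarrow\Omega^r_{\Omega/\mathbf F},\qquad t\longmapsto d\log\{t\}_\iota\tag{8}$$
is injective.

Let $n\ge0$ be minimal with $p^n\mathrm{Alt}\,\varepsilon\in\mathbf Z_{(p)}\otimes U^{\otimes r}$. If $n>0$, this tensor is nonzero modulo $p$. But its symbol is $\pm p^n\langle z_T(x)\rangle$, which is killed by $d\log$. This contradicts the injectivity of (8), so $n=0$. $\square$

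Combined with [15], the theorem gives a criterion of Kummer type in every rank. Let $A_{S,T}$ be the $(S,T)$-class group of $K$. For $\sigma\in G$, let $c_\sigma=\{\mathrm{Alt}(\sigma\varepsilon)\}_\iota$. By the proof above, up to a common sign, the $c_\sigma$ are the linking symbols of the twists of $(\mathcal N,x)$ by ray classes.

**Corollary 3.3.1.** *Assume that $r\ge2$ and $p\nmid|G|$. Let $\chi:G\to\mathbf F^\times$ be nontrivial on the decomposition group of every prime in $S_0$. Then $e_\chi(\mathbf F\otimes A_{S,T})\ne0$ if and only if*
$$\sum_{\sigma\in G}\chi(\sigma)^{-1}\,d\log c_\sigma=0.$$

**Proof.** By [15, Corollary 3.2.2], after inverting $|G|$ and restricting to the characters with order of vanishing $r$, the element $\varepsilon$ generates $\mathrm{Fitt}(A_{S,T})\cdot\wedge^rU$. So the first condition holds if and only if $e_\chi\varepsilon$ vanishes in $\mathbf F\otimes\wedge^rU$. The map $\mathrm{Alt}$ is injective on this space, and (8) is injective. $\square$

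## 4. An explicit formula for $r=2$

Let $r=2$, and keep the notation of §1.6. Each twist $\mathcal N(0,-n)$ is again a shtuka, with $\infty_2$ replaced by a conjugate point. So Lemma 1.5.1 shows that $H^0(\mathcal N(n^0+(n+1,-n)))$ is a line for every $n\in\mathbf Z$. If $\mu_n$ spans it, then $\mu_{n-1},\mu_n$ is an $\Omega\{\tau\}$-basis of $M$.

The space $H^0(\mathcal N(n^0+(n+2,1-n)))$ has basis $\mu_{n-1},\mu_n,\mu_{n+1}$ and contains $\tau\mu_n$. Comparing orders at $v_1$ and $v_2$, we get the three-term recurrence of a continued fraction:
$$\tau\mu_n=a_n\mu_{n+1}+c_n\mu_n+b_n\mu_{n-1},\qquad a_nb_n\ne0.$$

Let $\gamma$ be the generator of $\Gamma$ with a pole at $v_1$, and let $N$ be the degree of its polar divisor. We normalize the $\mu_n$ so that $\mu_{n+N}=\gamma\mu_n$.

**Proposition 4.1.** *Let $z=\sum n_y[y]$ be a $\Gamma$-invariant cycle of degree zero, at whose points no $\mu_n$ vanishes. Then*
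$$\langle z\rangle=\pm\sum_yn_y\sum_{n=0}^{N-1}\Big\{\mu_n(y),\,-\frac{a_n}{b_n}\,\mu_{n+1}(y)\Big\}.$$

**Proof.** We compute with the Gersten complex. Let $t_n$ be the function $\mu_{n-1}$ on the line $\mu_n=0$; its divisor is $[0]$. On this line $-a_n\mu_{n+1}/b_n=\mu_{n-1}$. So the boundary of $s_n=\{\mu_n,-a_n\mu_{n+1}/b_n\}$ is $t_{n+1}-t_n$.

The boundary of $\sum_{n=0}^{N-1}s_n$ is therefore $\gamma^*t_0-t_0$. Thus $(t_0,\sum s_n)$ represents a class of index $\pm1$, and we evaluate it on $z$. $\square$

The cycles $z_T(x)$ satisfy the hypothesis. Indeed, under the degeneration of §2, applied to $\mathcal N(0,-n)$, the function $\mu_n$ reduces to the coordinate of $E'_0$, and the points of $z_T(x)$ reduce to nonzero points.

**Example.** Let $k=\mathbf F_q(t)$ and $V=\{\infty,0\}$, and put $a=\xi_1(t)$, $b=\xi_2(t)$. We may take $M=\Omega[t,t^{-1}]$ with $\tau(1)=(t-a)(t-b)/t$. The points of $E$ are the sequences $(y_n)_{n\in\mathbf Z}$ with
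$$y_n^q=y_{n+1}-(a+b)y_n+ab\,y_{n-1},$$
and $t$ acts by the shift. For every $\mathfrak f$, the Rubin–Stark element is obtained by summing $\sum_{n\bmod N}\{y_n,-y_{n+1}/ab\}$ over $z_T(x)$.

For instance, let $q=3$, $\mathfrak f=(t-1)$ and $T=\{t+1\}$. The points of $z_T(x)$ are $y_n=\lambda\pm(-1)^n\nu$, each with weight $1$, and $y_n=\lambda$, with weight $-2$. Here $\lambda^2=(1-a)(1-b)$ and $\nu^2=-(1+a)(1+b)$. Since $\lambda^2-\nu^2=-(1+ab)$, the sum is
$$\{\lambda^2,ab\}-\{\lambda^2-\nu^2,ab\}=\{1-a,b\}-\{a,1-b\}.$$
This agrees with (1), which gives $\varepsilon=\pm(1-t)\wedge t$.

## Appendix

Let $\varphi_i$ be the Frobenius of the $i$-th factor of $Y^r_{\mathbf F}$. For $t=u_1\otimes\dots\otimes u_r$, write $\{t\}=\{\mathrm{pr}_1^*u_1,\dots,\mathrm{pr}_r^*u_r\}$. The proof below combines Drinfeld's use of partial Frobenius maps [7] with a weight argument of the kind introduced by Soulé [19].

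**Proposition A.1.** *The map $t\mapsto\{t\}$ is an isomorphism from $(\mathbf QK^\times)^{\otimes r}$ onto*
$$\mathcal A_r=\{\alpha\in\mathbf QK_r(Y^r_{\mathbf F}):\varphi_i^*\alpha=q\alpha\text{ for all }i\}.$$
*It remains injective after restriction to any one component of $Y^r_{\mathbf F}$.*

**Proof.** For $u\in K^\times$ we have $\varphi^*u=u^q$, so $\{t\}\in\mathcal A_r$. Since class groups are finite, the divisor map identifies $\mathbf QK^\times$ with $\mathbf Q\,\mathrm{Div}^0(Y)$. Every component of $Y_{\mathbf F}$ maps onto $Y$. Hence the iterated residues of $\{t\}$ on a single component determine $t$, which proves injectivity.

We prove surjectivity by induction on $r$, the case $r=0$ being trivial. Let $\alpha\in\mathcal A_r$. Let $L$ be the function field of a component of $Y_{\mathbf F}^{r-1}$, and view $\alpha$ as a symbol on the curve $Y_L$.

Since $\varphi_r^*\alpha=q\alpha$, the finite set of points at which $\alpha$ has a nonzero residue is permuted by $\varphi_r$. A geometric point which is periodic under Frobenius lies in $Y(\mathbf F)$. So $\alpha$ has residues only at points $y\in Y(\mathbf F)$.

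These residues $\partial_y\alpha$ lie in $\mathcal A_{r-1}$. As $\varphi$ has ramification index $q$ at $y$, we have
$$q\,\partial_y\alpha=\partial_y\varphi_r^*\alpha=q\,\partial_{\varphi(y)}\alpha.$$
Moreover $\sum_y\partial_y\alpha=0$, by Weil reciprocity. Thus $\sum_y\partial_y\alpha\otimes[y]$ lies in $\mathcal A_{r-1}\otimes\mathrm{Div}^0(Y)$, which is $(\mathbf QK^\times)^{\otimes r}$ by induction. After subtracting the corresponding symbol, we may assume that $\alpha$ has no residues on $Y_L$, for any $L$. We must show that $\alpha=0$.

Let $Y_1$ be a component of $Y_{\mathbf F}$, defined over $\mathbf F_{q^n}$, and put $\psi=\varphi^n$. Let $P$ be the characteristic polynomial of $\psi$ on the Jacobian of $Y_1$. Let $L'=L(Y_1)$, and let $\zeta\in Y_1(L')$ be the generic point. The divisor $P(\psi)(\psi-1)[\zeta]$ is principal, say the divisor of a function $f$ on $(Y_1)_{L'}$.

The pull-back of $\alpha$ to this curve has no residues, and its value at $\psi^j(\zeta)$ is $(\varphi_r^{nj})^*\alpha=q^{nj}\alpha$. Weil reciprocity, applied to the product of this pull-back with $\{f\}$, gives
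$$P(q^n)(q^n-1)\,\alpha=0\qquad\text{in }\mathbf QK_r(L').$$
The roots of $P$ have absolute value $q^{n/2}$, so $P(q^n)\ne0$. Hence $\alpha=0$. $\square$

## References

[1] G. W. Anderson, *$t$-motives*, Duke Math. J. 53 (1986).

[2] K. Bannai, H. Bekki, K. Hagihara, T. Ohshita, K. Yamada, S. Yamamoto, *The Hodge realization of the polylogarithm and the Shintani generating class for totally real fields*, arXiv:2207.03285.

[3] H. Bass, J. Tate, *The Milnor ring of a global field*, Lecture Notes in Math. 342, Springer, 1973.

[4] A. Beilinson, G. Kings, A. Levin, *Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields*, Math. Ann. 371 (2018).

[5] D. Burns, *Congruences between derivatives of geometric $L$-functions*, with an appendix by D. Burns, K. F. Lai and K.-S. Tan, Invent. Math. 184 (2011).

[6] V. G. Drinfeld, *Commutative subrings of certain noncommutative rings*, Funct. Anal. Appl. 11 (1977).

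[7] V. G. Drinfeld, *Moduli varieties of $F$-sheaves*, Funct. Anal. Appl. 21 (1987).

[8] P. Gille, T. Szamuely, *Central simple algebras and Galois cohomology*, Cambridge Univ. Press, 2006.

[9] D. R. Hayes, *Stickelberger elements in function fields*, Compositio Math. 55 (1985).

[10] O. Izhboldin, *On $p$-torsion in $K^M_*$ for fields of characteristic $p$*, Adv. Soviet Math. 4 (1991).

[11] M. Kerz, *The Gersten conjecture for Milnor $K$-theory*, Invent. Math. 175 (2009).

[12] G. Kings, J. Sprang, *Eisenstein–Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation*, Ann. of Math. 202 (2025).

[13] S. D. Li-Huerta, *The plectic conjecture over function fields*, arXiv:2106.05382.

[14] J. Nekovář, A. J. Scholl, *Introduction to plectic cohomology*, Contemp. Math. 664 (2016).

[15] C. D. Popescu, *On a refined Stark conjecture for function fields*, Compositio Math. 116 (1999).

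[16] M. Rost, *Chow groups with coefficients*, Doc. Math. 1 (1996).

[17] K. Rubin, *A Stark conjecture "over $\mathbf Z$" for abelian $L$-functions with multiple zeros*, Ann. Inst. Fourier 46 (1996).

[18] R. Sharifi, A. Venkatesh, *Eisenstein cocycles in motivic cohomology*, Compositio Math. 160 (2024).

[19] C. Soulé, *Groupes de Chow et $K$-théorie de variétés sur un corps fini*, Math. Ann. 268 (1984).

[20] K.-S. Tan, *Generalized Stark formulae over function fields*, arXiv:math/0701061.

[21] J. Tate, *Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$*, Birkhäuser, 1984.

[22] P. Xu, *Arithmetic Eisenstein theta lifts*, Ph.D. thesis, McGill University, 2023.
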